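\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathbb E}
\newcommand{\step}[1]{\smallskip\noindent\textbf{\textit{Step #1}}\ }

\title[Anomalous dissipation for the Vlasov-Maxwell system]{Anomalous energy dissipation for weak solutions of the Vlasov-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vlasov-Maxwell system, weak solutions, energy identity, anomalous dissipation, travelling waves}
\subjclass[2020]{35Q83, 35Q61, 35D30, 35C07}

\begin{document}

\begin{abstract}
The weak solutions of the Vlasov-Maxwell system constructed by DiPerna and Lions satisfy an energy inequality, and it has been open whether every solution in their class conserves energy. We show that this fails on the three-dimensional torus. There are weak solutions with bounded, H\"older continuous distribution function that are continuous in the energy norm, conserve the Casimir integrals, and lose energy at any prescribed constant rate. The same follows for the periodic Landau-Lifshitz-Gilbert-Vlasov-Maxwell system. For solutions depending on one space variable we find the exact threshold: bounds on the velocity moment of order $k\ge2$ and on the $L^q$ norm of the fields, $q\ge 2$, force conservation of energy if and only if $(k-1)(q-1)\ge 7/3$.
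\end{abstract}

\maketitle

\section{Introduction}

This paper is about the energy balance of a collisionless electron gas. The distribution function $f(t,x,v)\ge0$ and the electromagnetic field obey the non-relativistic Vlasov-Maxwell system
\begin{gather}
\partial_tf+v\cdot\nabla_xf-(E+v\times B)\cdot\nabla_vf=0,\label{V}\\
\partial_tE-\nabla\times B=-j,\qquad \partial_tB+\nabla\times E=0,\label{M}\\
\nabla\cdot E=n_0-n,\qquad\nabla\cdot B=0,\label{G}
\end{gather}
where $n=\int f\,dv$ and $j=-\int vf\,dv$. We take $v\in\R^3$ and $x\in\T^3=(\R/\mathbb Z)^3$, with a uniform neutralizing background $n_0>0$. Smooth solutions conserve the energy
\[
\En(t)=\int_{\T^3}\mathcal U\,dx,\qquad
\mathcal U=\frac12\int|v|^2f\,dv+\frac{|E|^2+|B|^2}{2},
\]
because they satisfy
\begin{equation}\label{local}
\partial_t\mathcal U+\nabla\cdot\mathcal Q=0,\qquad
\mathcal Q=\frac12\int v|v|^2f\,dv+E\times B .
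\end{equation}

DiPerna and Lions \cite{DL} constructed global weak solutions for data of finite energy. Their compactness argument gives only $\En(t)\le\En(0)$, and the question of equality has remained open; see also \cite{Re} for the relativistic system. Dore\v si\'c and Melcher \cite{DM} extended the construction to the Landau-Lifshitz-Gilbert-Vlasov-Maxwell (LLG-VM) system, in which the electrons also feel the emergent fields of a magnetization. In their second remark they ask whether the energy inequality is an identity, and point out that this is unknown for the Vlasov-Maxwell system itself.

The available results are affirmative. For the relativistic system, energy is conserved under additional regularity or integrability assumptions, by work of Sospedra-Alfonso \cite{SA} and of Bardos, Besse and Nguyen \cite{BBN}. The latter paper and that of Eyink \cite{Ey} also study Onsager-type conditions for the conservation of entropies. For the Vlasov-Poisson system, Wang \cite{Wa} recently proved that every bounded weak solution of finite energy conserves energy, both on $\R^3$ and on $\T^3$. The non-unique Vlasov-Poisson solutions of Huang, Wu and Xiong \cite{HWX} conserve it too. We show that the analogue of Wang's theorem is false for \eqref{V}--\eqref{G}.

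\subsection*{Light fronts and trapped particles}
Consider a plane light wave with transverse potential $a(\xi)\in\R^2$, where $\xi=x_1-t$. In the frame moving with the wave, the electrons see a static magnetic field. Those with $v_1$ close to $1$ and large transverse velocity can be trapped in it. A trapped population pushes on the two walls of its trap with the pressure $\int(v_1-1)^2f\,dv$, and its transverse current normally changes the wave. If the currents of overlapping populations cancel, however, the wave is unaffected and each population hands its pressure to the next.

We arrange infinitely many such transfers, to faster and faster particles in thinner and thinner traps, by letting $a(\xi)$ run into the origin along a logarithmic spiral as $\xi\uparrow0$. The pressure then tends to a limit $\Pi>0$ at the front $\xi=0$, and nothing balances it on the other side. The gas works against a piston that recedes at unit speed and stores no energy.

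On the turn of the spiral where $|a|\sim\lambda$, the scales are
\[
|\xi|\sim\lambda^{\mu},\qquad |v_\perp|\sim\lambda^{-\alpha},\qquad |v_1-1|\sim\lambda^{(1-\alpha)/2},\qquad f\sim\lambda^{(7\alpha-3)/2}.
\]
The third scale is the trapping width, and the fourth makes the pressure of order one. Thus $f$ is bounded if $\alpha\ge3/7$. The turn contributes $\lambda^{\mu-1-\alpha(k-1)}$ to the $k$th velocity moment and $\lambda^{1-(\mu-1)(q-1)}$ to $\int|B|^q$. Both exponents can be positive precisely when $\alpha(k-1)(q-1)<1$, which explains the number $7/3$.

Two ingredients are classical in plasma physics. Building waves from functions of the particle invariants, chosen separately in each trap, goes back to Bernstein, Greene and Kruskal \cite{BGK}. The representation of the current as a derivative of the pressure is taken from the theory of slab equilibria \cite{MSK,HN}. To our knowledge, the infinite chain of traps and the resulting loss of energy are new.

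\subsection*{Main result}

\subsubsection*{Notation and function spaces}
We write $v=(v_1,v_\perp)$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $L^1_k=L^1(\T^3\times\R^3;\langle v\rangle^k\,dx\,dv)$. The exponent conjugate to $q$ is $q'$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds with constants depending only on fixed parameters.

A \emph{weak solution} on a compact time interval is a triple $(f,E,B)$ with $0\le f\in L^\infty$ and $\sup_t\En(t)<\infty$, which is continuous in time with values in distributions and satisfies \eqref{V}--\eqref{G} in the sense of distributions. Here \eqref{V} is read in divergence form. Solutions and data are called \emph{planar} if they depend on $x$ only through $x_1$. All three components of the velocity are retained.

\subsubsection*{Weak solutions that lose energy}

\begin{thm}\label{main}
Let $\Pi>0$, and let $k,q\ge2$ satisfy $(k-1)(q-1)<7/3$. Let $(\bar f,\bar E,\bar B)$ be smooth planar data satisfying \eqref{G}, with $\bar f\ge0$ compactly supported in $v$ and $\bar B_1=0$. For every $\varepsilon>0$ there are $T>0$ and a planar weak solution on $[-T,T]$ such that
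\[
\En(t)=\En(0)-\Pi\,t\qquad\text{for all }|t|\le T .
\]
The solution has the following further properties.
\begin{enumerate}
\item[(i)] $f\in C([-T,T];L^1_k)$ and $E,B\in C([-T,T];L^q(\T^3))$.
\item[(ii)] $f$ is bounded and H\"older continuous, and the solution is smooth outside the plane $x_1=t$.
\item[(iii)] For each $\eta\in C^1(\R)$ with $\eta(0)=0$, the function $\eta(f)$ solves \eqref{V}, and $\iint\eta(f)\,dx\,dv$ is constant in time.
\item[(iv)] $\|f(0)-\bar f\|_{L^1_k}+\|E(0)-\bar E\|_{L^q}+\|B(0)-\bar B\|_{L^q}<\varepsilon$.
\end{enumerate}
\end{thm}

\paragraph{\textbf{Remarks.}}
\begin{enumerate}
\item The choice $k=q=2$ is the energy class. The theorem shows that neither strong continuity in the energy norm nor renormalization implies the energy identity. The data may be arbitrarily close to any smooth homogeneous equilibrium with compact velocity support and zero fields.

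\item The substitution $(f(-t,x,-v),E(-t,x),-B(-t,x))$ gives weak solutions whose energy increases.

\item The constant magnetization $m=\hat e_3$ solves the Landau-Lifshitz-Gilbert equation of \cite{DM} for every current. It has no energy and no emergent fields. Hence the energy inequality is also strict for some weak solutions of the periodic LLG-VM system. The material constants of \cite{DM} are restored by passing to $\varepsilon_rc^{-1}f(ct,x,v/c)$, $c^2E(ct,x)$, $cB(ct,x)$, with $c=(\varepsilon_r\mu_r)^{-1/2}$ and background $\varepsilon_rc^2n_0$.

\item For any $p<\infty$ and $p_1<2$, the construction with $k=q=2$ allows $n\in L^\infty_tL^p_x$ and $\int|v|f\,dv\in L^\infty_tL^{p_1}_x$; take $\alpha$ close to $1$ in Proposition~\ref{wave}. Each of the endpoints $p=\infty$ and $p_1=2$ forces conservation of energy, without any symmetry. See the remark at the end of Section~\ref{cons}.

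\item Among planar solutions the range of exponents in Theorem~\ref{main} is exact, by the next result. In particular, the critical field exponent for $k=2$ and the critical moment for $q=2$ both equal $10/3$.
\end{enumerate}

\begin{thm}\label{rigid}
Let $k,q\ge2$ satisfy $(k-1)(q-1)\ge7/3$. Every planar weak solution on $[0,T]$ with
\[
\sup_t\big(\|f(t)\|_{L^1_k}+\|E(t)\|_{L^q}+\|B(t)\|_{L^q}\big)<\infty
\]
satisfies $\En(t)=\En(0)$ for all $t\in[0,T]$.
\end{thm}

\paragraph{\textbf{Further questions and possible extensions}}
\begin{enumerate}
\item The papers \cite{DL,DM} are set in $\R^3$, and we do not obtain a counterexample of finite total energy there. Extended periodically, our solutions do violate the local law \eqref{local} on $\R^3$. The obstacle to localizing them is the unbounded transverse speed of the trapped particles.

\item The solutions of Theorem~\ref{main} have the bounds and satisfy the energy inequality provided by the existence theory. We do not know whether they are limits of the regularized problems used in that theory.

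\item Without symmetry, H\"older's inequality gives conservation of energy for $(k-1)(q-1)\ge4$. For non-planar solutions the range between $7/3$ and $4$ remains open.

\item The construction uses particles faster than light. These are present in the model of \cite{DL,DM}, but not in the relativistic one.
\end{enumerate}

\section{Solving the profile equations}

We look for solutions that depend on $(t,x)$ only through $\xi=x_1-t$, with fields
\begin{equation}\label{fields}
E=\big(\psi'(\xi),-a'(\xi)\big),\qquad B=e_1\times E ,
\end{equation}
where $\psi$ is scalar and $a$ takes values in $\R^2\cong\mathbb C$. Put $w=v_1-1$. The characteristic equations of \eqref{V} are
\[
\dot\xi=w,\qquad \dot w=-\psi'+v_\perp\cdot a',\qquad \dot v_\perp=-wa' .
\]
They have the invariants
\begin{equation}\label{inv}
p=v_\perp+a,\qquad H=\frac{w^2}2-p\cdot a+W,\qquad\text{where } W=\psi+\frac{|a|^2}2 .
\end{equation}
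For the fields \eqref{fields}, Faraday's law and $\nabla\cdot B=0$ hold identically, and the transverse part of $\partial_tE-\nabla\times B$ vanishes. So \eqref{M} and \eqref{G} reduce to
\begin{equation}\label{prof}
\int v_\perp f\,dv=0,\qquad\int wf\,dv=-n_0,\qquad\psi''=n_0-n .
\end{equation}

\begin{prop}\label{wave}
Let $3/7<\alpha<1$, $1+\alpha<\mu<2$, $\Pi>0$ and $E_*\neq0$. There are $\xi_0>0$ and a distributional solution of \eqref{V}--\eqref{G} on $\{|\xi|<\xi_0\}$, of the form $f=f(\xi,v)\ge0$ and \eqref{fields}, with the following properties.
\begin{enumerate}
\item[(a)] The solution is smooth for $\xi\ne0$, and its velocity support is bounded for $\xi$ bounded away from $0$. The function $f$ is bounded, H\"older continuous and in $W^{1,1}_{loc}$. Moreover $\psi'\in W^{1,1}$ and $\psi'(0)=E_*$.
\item[(b)] For every $l\ge0$,
\[
|a'|\lesssim|\xi|^{\frac1\mu-1},\qquad\int\langle v\rangle^lf\,dv\lesssim|\xi|^{-\frac{1+\alpha(l-1)}\mu}.
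\]
\item[(c)] The function $\frac12\int w|v|^2f\,dv$ has one-sided limits at $\xi=0$, and the left limit exceeds the right one by $\Pi$. For $\eta\in C^1(\R)$ with $\eta(0)=0$, the function $\int w\,\eta(f)\,dv$ is continuous at $\xi=0$.
\end{enumerate}
\end{prop}

\subsection*{The energy profile of the trapped particles}
In a circularly polarized wave the trapped particles move like pendula. Deeply trapped ones carry a current parallel to $a$. Barely trapped ones linger near their turning points and carry the opposite current. The next lemma balances the two kinds.

\begin{lem}\label{pend}
There is $0\le g\in C_c^\infty((-1,1))$, not identically zero on $(-1,0)$, such that the functions
\[
G(y)=\int_\R z^2g\big(y-\tfrac{z^2}2\big)\,dz,\qquad\Psi(r)=\int_{-\pi}^\pi G(r\cos\theta)\,d\theta
\]
satisfy $\Psi'(1)=0$ and $\Psi''(1)>0$. The functions $G$ and $G'$ are non-negative, and positive on $[0,\infty)$.
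\end{lem}

\begin{proof}
For any $g\in C_c^\infty((-1,1))$ the function $G$ is smooth, and
\[
G(y)=2^{3/2}\int g(h)(y-h)_+^{1/2}\,dh,\qquad G'(y)=\int_\R g\big(y-\tfrac{z^2}2\big)\,dz .
\]
This gives the last assertion once $g$ has the stated sign and support. For $|h|<1$ put $J(h)=\int_{-\pi}^\pi(\cos\theta-h)_+^{1/2}d\theta$. The substitution $\sin(\theta/2)=(\frac{1-h}2)^{1/2}\sin\phi$ gives
\[
J'(h)=-\sqrt2\int_0^{\pi/2}\Big(1-\frac{1-h}2\sin^2\phi\Big)^{-1/2}d\phi .
\]
Hence $J'<0$, $J''>0$, and $J'(h)\to-\infty$ as $h\downarrow-1$.

For $r$ near $1$ we have $\Psi(r)=2^{3/2}\int g(h)\,r^{1/2}J(h/r)\,dh$, so that
\[
\Psi'(1)=2^{3/2}\int g(h)\big(\tfrac12J(h)-hJ'(h)\big)\,dh .
\]
The bracket is negative for $h$ near $-1$ and positive for $h\ge0$. A suitable positive combination of two bump functions therefore gives $\Psi'(1)=0$. Integration by parts shows that $\Psi'(1)=\int G''(\cos\theta)\sin^2\theta\,d\theta$. Consequently
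\[
\Psi''(1)=\Psi''(1)+\Psi'(1)=\int_{-\pi}^\pi G''(\cos\theta)\,d\theta=2^{3/2}\int g''J\,dh=2^{3/2}\int gJ''\,dh>0 .\qedhere
\]
\end{proof}

We now replace the circle by a spiral with small pitch $\gamma>0$. Put
\[
\beta=\frac{7\alpha-3}2\in(0,\mu),\qquad\nu=\mu+\alpha-1\in(0,2),\qquad s=\operatorname{sign}E_* .
\]
Fix $0\le\chi\in C_c^\infty((1,2))$ with $\int\kappa^{5/2}\chi(\kappa)\,d\kappa=1$. For $l=0,1$ define
\begin{gather*}
\Phi_l(r,y)=\int_{-\pi}^\pi\int_1^2\kappa^{5/2}\chi(\kappa)\,e^{l\nu\gamma\theta}\,G(Z)\,d\kappa\,d\theta,\\
Z=re^{-\gamma\theta}\cos\theta-\kappa^{-1}e^{-(1-\alpha)\gamma\theta}y .
\end{gather*}
For $\gamma=0$ we have $\Phi_0(r,0)=\Psi(r)$. By Lemma~\ref{pend} and the implicit function theorem, for small $\gamma>0$ there is $r_0$ close to $1$ such that
\begin{equation}\label{nondeg}
\partial_r\Phi_0=0,\quad\partial_r^2\Phi_0>0,\quad\partial_y\Phi_0<0,\quad\Phi_0>0,\quad\Phi_1>0\qquad\text{at }(r_0,0).
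\end{equation}
Since $\min\operatorname{supp}g>-1$, we can fix such a $\gamma$ together with $\delta_0>0$ so that
\begin{equation}\label{barrier}
Z<\min\operatorname{supp}g\qquad\text{if }\ \pi-\delta_0\le|\theta|\le\pi,\ \ |r-r_0|+|y|\le\delta_0,\ \ 1\le\kappa\le2 .
\end{equation}
Finally, we multiply $g$ by a positive constant to achieve $\Phi_0(r_0,0)=\Pi$.

\subsection*{The travelling wave}

\begin{proof}[\textbf{Proof of Proposition \ref{wave}}]
We first prescribe $f$ in terms of the invariants. We then find a curve in the space of potentials $(a,W)$ along which the transverse current vanishes. Gauss's law determines how this curve is parametrized by $\xi$.

\step1 \emph{The distribution function.}
Let $\lambda_\tau=e^{-\gamma\tau}$. We treat $\sigma\ge2\pi$, $r$ and $W$ as independent parameters, and write
\[
\lambda=\lambda_\sigma,\qquad a=r\lambda e^{i\sigma},\qquad y=\lambda^{\alpha-1}W .
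\]
We assume $|r-r_0|+|y|<\delta_0$ and $|a|+|W|<1/2$. With $H$ as in \eqref{inv}, the trapped particles are given by
\begin{equation}\label{trapped}
F(w,p)=\sum_{\tau}\lambda_\tau^\beta\,(1+s\lambda_\tau^\nu)\;\chi(\lambda_\tau^\alpha|p|)\;g\Big(\frac{-H}{\lambda_\tau|p|}\Big).
\end{equation}
The sum runs over those $\tau\in\R$ with $p=|p|e^{i\tau}$ and $|\sigma-\tau|<\pi$, so it has at most one term. Since $\tau>0$, we have $F\ge0$. In the variables
\[
\theta=\sigma-\tau,\qquad\kappa=\lambda_\tau^\alpha|p|,\qquad z=(\lambda_\tau|p|)^{-1/2}w,
\]
the argument of $g$ equals $Z-z^2/2$. By \eqref{barrier}, the term vanishes for $|\theta|\ge\pi-\delta_0$. Therefore $F$ is smooth in $(\sigma,r,W,w,p)$, and near each point it is a fixed smooth function of $(H,p)$. It is even in $w$, and on its support
\begin{equation}\label{size}
F\lesssim\lambda^\beta,\qquad 1<|p|\asymp\lambda^{-\alpha},\qquad|w|\lesssim\lambda^{(1-\alpha)/2}.
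\end{equation}

We add particles that pass through the wave. Choose non-negative $g_0\in C_c^\infty((1,2))$ and $\chi_0\in C_c^\infty((0,1))$ with $\int g_0\,dH\int\chi_0(|p|)\,dp=n_0$, and set
\[
F^0(w,p)=\mathbf 1_{\{w<0\}}\,g_0(H)\,\chi_0(|p|),\qquad f=F+F^0 .
\]
On the support of $F^0$ we have $1<w^2<5$, so $F^0$ is a smooth function of $(a,W,w,p)$. The supports of $F$ and $F^0$ are disjoint. Since $dv=dw\,dp$ and $dH=w\,dw$, the second equation in \eqref{prof} holds.

\step2 \emph{The pressure.}
Let $P=\int w^2f\,dv$. We have
\[
w^2\,dw\,dp=(\lambda_\tau|p|)^{3/2}z^2\,dz\;|p|\,d|p|\,d\tau=\lambda_\tau^{-\beta}\kappa^{5/2}z^2\,dz\,d\kappa\,d\tau
\]
and $\lambda_\tau=\lambda e^{\gamma\theta}$. It follows that
\begin{equation}\label{press}
P=\Phi(r,y)+\Lambda(\lambda r,W),\qquad\Phi=\Phi_0+s\lambda^\nu\Phi_1 .
\end{equation}
Here $\Phi$ is the pressure of $F$, and
\[
\Lambda(\varrho,W)=\iint g_0(H)\chi_0(|p|)\big(2(H+\varrho\operatorname{Re}p-W)\big)^{1/2}\,dH\,dp
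\]
is the pressure of $F^0$. The function $\Lambda$ is smooth near the origin and even in $\varrho$. Thus $\partial_\varrho\Lambda=\varrho\tilde\Lambda$ with $\tilde\Lambda$ smooth.

The pair $(\sigma,r)$ is a system of local coordinates for $a$, so $P$ is locally a function of $(a,W)$. At fixed $p$ we have $\partial_Wf=\partial_Hf$, $\nabla_af=-p\,\partial_Hf$ and $w\,\partial_Hf=\partial_wf$. Integration by parts in $w$ gives
\begin{equation}\label{moments}
n=-\partial_WP,\qquad\int v_\perp f\,dv=\int(p-a)f\,dv=\nabla_aP+a\,\partial_WP .
\end{equation}
We take scalar products with the independent vectors $r\partial_ra=a$ and $\partial_\sigma a=(i-\gamma)a$. The transverse current vanishes if and only if
\begin{equation}\label{crit}
r\,\partial_rP+\lambda^2r^2\,\partial_WP=0,\qquad\partial_\sigma P-\gamma\lambda^2r^2\,\partial_WP=0,
\end{equation}
where the derivatives refer to the variables $(\sigma,r,W)$. By \eqref{press},
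\begin{align*}
\partial_rP&=\partial_r\Phi+\lambda^2r\tilde\Lambda,\\
\partial_WP&=\lambda^{\alpha-1}\partial_y\Phi+\partial_W\Lambda,\\
\partial_\sigma P&=\gamma\big((1-\alpha)y\,\partial_y\Phi-s\nu\lambda^\nu\Phi_1-\lambda^2r^2\tilde\Lambda\big).
\end{align*}

\step3 \emph{Cancellation of the current.}
Put $W=\lambda^\mu\varphi$, so that $y=\lambda^\nu\varphi$. After division by $r$ and by $\gamma\lambda^\nu$, respectively, the equations \eqref{crit} become
\begin{equation}\label{ift}
\begin{aligned}
\partial_r\Phi+\lambda^{1+\alpha}r\,\partial_y\Phi+\lambda^2r\,(\tilde\Lambda+\partial_W\Lambda)&=0,\\
(1-\alpha)\varphi\,\partial_y\Phi-s\nu\Phi_1-\lambda^{2-\mu}r^2\partial_y\Phi-\lambda^{2-\nu}r^2(\tilde\Lambda+\partial_W\Lambda)&=0 .
\end{aligned}
\end{equation}
The functions $\Phi,\Phi_1$ and their derivatives are evaluated at $(r,\lambda^\nu\varphi)$, and the terms with $\Lambda$ at $(\lambda r,\lambda^\mu\varphi)$. The left-hand sides are smooth functions of $(r,\varphi)$ and of
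\[
\epsilon=(\lambda,\ \lambda^\nu,\ \lambda^\mu,\ \lambda^{1+\alpha},\ \lambda^{2-\mu},\ \lambda^{2-\nu}),
\]
whose components we regard as independent parameters. All six exponents are positive. At $\epsilon=0$ the system reads
\[
\partial_r\Phi_0(r,0)=0,\qquad(1-\alpha)\varphi\,\partial_y\Phi_0(r,0)=s\nu\,\Phi_1(r,0).
\]
By \eqref{nondeg} it has a solution $(r_0,\varphi_0)$ with $s\varphi_0<0$. The Jacobian there is triangular, with non-zero diagonal entries $\partial_r^2\Phi_0$ and $(1-\alpha)\partial_y\Phi_0$.

The implicit function theorem gives a solution of \eqref{ift} depending smoothly on $\epsilon$. We obtain smooth functions $r(\sigma)$ and $\varphi(\sigma)$, defined for large $\sigma$, with
\[
r\to r_0,\qquad\varphi\to\varphi_0,\qquad r_\sigma\to0,\qquad\varphi_\sigma\to0\qquad\text{as }\sigma\to\infty .
\]
The restrictions imposed in Step 1 hold for large $\sigma$. Along this curve the first equation in \eqref{prof} is satisfied.

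\step4 \emph{Gauss's law.}
Along the curve, $\psi=W-|a|^2/2=\lambda^\mu\varphi-\lambda^2r^2/2$. Using $\mu<2$, \eqref{nondeg} and \eqref{moments}, we find for large $\sigma$ that
\[
s\psi_\sigma=\lambda^\mu\big(\gamma\mu|\varphi_0|+o(1)\big),\qquad n\asymp\lambda^{\alpha-1}.
\]
In particular $(n-n_0)\psi_\sigma=O(\lambda^\nu)$ is integrable at infinity. For large $\sigma$ we may therefore define
\[
D(\sigma)=s\Big(E_*^2+2\int_\sigma^\infty(n-n_0)\psi_\sigma\,d\sigma'\Big)^{1/2},\qquad\xi(\sigma)=-\int_\sigma^\infty\frac{\psi_\sigma}{D}\,d\sigma' .
\]
Then $D\to E_*$, $\xi_\sigma\asymp\lambda^\mu$ and $-\xi\asymp\lambda^\mu$. So $\sigma\mapsto\xi$ is a diffeomorphism from a half-line onto an interval $(-\xi_0,0)$, and we regard all quantities as functions of $\xi$. Since $DD_\sigma=(n_0-n)\psi_\sigma$, we have
\[
\psi'=D,\qquad\psi''=\frac{DD_\sigma}{\psi_\sigma}=n_0-n .
\]
Thus all of \eqref{prof} holds on $(-\xi_0,0)$.

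For $\xi\ge0$ we set $a=0$, $W=\psi$ and $f=F^0$. We let $\psi$ solve the smooth ordinary differential equation
\[
\psi''=n_0-\int F^0\,dv,\qquad\psi(0)=0,\quad\psi'(0)=E_* ,
\]
and decrease $\xi_0$ so that $|\psi|<1/2$ on $[0,\xi_0]$. The transverse current vanishes because $F^0$ is then radial in $p$. So \eqref{prof} holds on this side too.

\step5 \emph{Behaviour at the front.}
For $\xi<0$ we have $|a|\asymp\lambda\asymp|\xi|^{1/\mu}$ and $|a'|\lesssim\lambda^{1-\mu}$. By \eqref{size},
\[
\int\langle v\rangle^lF\,dv\lesssim\lambda^{-l\alpha}\lambda^{\beta}\lambda^{-2\alpha}\lambda^{(1-\alpha)/2}=\lambda^{-1-\alpha(l-1)}.
\]
This proves (b). It also shows that $a$ and $\psi'$ are absolutely continuous across $\xi=0$, that $a\in C^{0,1/\mu}$, and that $\int\langle v\rangle^2 f\,dv$ is integrable. Hence \eqref{prof} yields \eqref{M} and \eqref{G} in the sense of distributions on $\{|\xi|<\xi_0\}$.

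For $\xi\neq0$ the function $f$ is locally a smooth function of the invariants \eqref{inv}, so it solves \eqref{V} classically. By \eqref{size}, on every bounded set of velocities $F$ vanishes in a neighbourhood of $\xi=0$. There $f=F^0$ is a smooth function of $v$, $a(\xi)$ and $\psi(\xi)$. Therefore $f\in W^{1,1}_{loc}$, and \eqref{V} holds in the sense of distributions across the front.

The same representation shows that $F^0$ is H\"older continuous. In \eqref{trapped}, a derivative in $\sigma$ or $v_\perp$ costs a bounded factor, and a derivative in $w$ costs $\lambda^{-(1-\alpha)/2}$. Since $d\sigma/d\xi\asymp\lambda^{-\mu}$, we get
\[
F\lesssim|\xi|^{\beta/\mu},\qquad|\nabla_{\xi,v}F|\lesssim|\xi|^{\beta/\mu-1}.
\]
So $F$, extended by zero to $\xi\ge0$, is H\"older continuous with exponent $\beta/\mu\in(0,1)$. This proves (a).

Finally, $|v|^2=1+2w+w^2+|v_\perp|^2$ and $F$ is even in $w$. Therefore
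\[
\frac12\int w|v|^2F\,dv=\int w^2F\,dv=\Phi\longrightarrow\Phi_0(r_0,0)=\Pi\qquad\text{as }\xi\uparrow0,
\]
while $\int w\,\eta(F)\,dv=0$. The contributions of $F^0$ are continuous at $\xi=0$, and $\eta(f)=\eta(F)+\eta(F^0)$. This proves (c).
\end{proof}

\section{Tools for the Vlasov-Maxwell system}

We collect three standard facts in the form in which they are needed.

\subsubsection*{Smooth planar solutions}

\begin{lem}\label{smooth}
\textup{(a)} For smooth planar data, with $f_0\ge0$ compactly supported in $v$, the evolution equations \eqref{V}--\eqref{M} have a smooth planar solution on some interval $[-T_0,T_0]$, with $f\ge0$ compactly supported in $v$. The constraints \eqref{G} are not required.

\textup{(b)} Let $R\ge1$. Two smooth planar solutions of \eqref{V}--\eqref{M} on the region $\{c_1+R|t|\le x_1\le c_2-R|t|,\ |t|\le T\}$, with velocity supports in $\{|v|\le R\}$, coincide if they coincide at $t=0$.
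\end{lem}

\begin{proof}
(a) We follow \cite{Ka,Wo}. Let $f_0$ be supported in $\{|v|\le R\}$. Multiply $v_1$, the Lorentz force and the integrand of $j$ by a radial cutoff in $v$ that equals $1$ for $|v|\le2R$. The $H^l(\T\times\R^3)$ norm of the force is then controlled by $\|(E,B)\|_{H^l(\T)}$, and $\|j\|_{H^l}\lesssim\|f\|_{H^l}$. For $X_l=\|f\|_{H^l}+\|(E,B)\|_{H^l}$ and $l\ge4$, the usual commutator estimates give $|\dot X_l|\lesssim(1+X_4)X_l$. The corresponding estimates for the linear iteration show that it is bounded in every $H^l$ on a common time interval and converges in $L^2$. The limit $f$ is constant along characteristics. So $f\ge0$, and for a short time its support stays where the cutoff equals $1$.

(b) Let $Y(t)$ be the squared $L^2$ norm of the difference of the two triples over the section of the region at time $t$. All propagation speeds in $x_1$ are at most $R$, so the boundary terms in the energy estimate have the favourable sign. Hence $Y'\le CY$ for $t>0$, and $Y=0$. Negative times are treated in the same way.
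\end{proof}

\subsubsection*{Velocity moment estimates}
Put $m_l=\int|v|^lf\,dv$. Splitting the integral at $|v|=R$ and optimizing in $R$ gives, for bounded $f\ge0$ and $0\le l<k$, the bound $m_l\lesssim m_k^{(l+3)/(k+3)}$. Thus every weak solution satisfies
\begin{equation}\label{interp}
\sup_t\big(\|n\|_{L^{5/3}}+\|m_1\|_{L^{5/4}}\big)<\infty .
\end{equation}

\subsubsection*{Mollification}
Let $\vartheta$ be the convolution square of an even standard mollifier on $\R$, with $\operatorname{supp}\vartheta\subset(-\frac12,\frac12)$. Put $\Gamma(x)=\mathbf 1_{\{x>0\}}-\int_{-\infty}^x\vartheta$, which is bounded and compactly supported. For $K\ge1$ and functions $h$ on $\T$ define
\[
S_Kh=K\vartheta(K\,\cdot)*h,\qquad R_Kh=h-S_Kh,\qquad I_Kh=\Gamma(K\,\cdot)*h .
\]
Then $\partial_xI_K=R_K$. By Young's inequality, for $1\le p_1\le p_2\le\infty$,
\begin{equation}\label{young}
\|S_Kh\|_{L^{p_2}}+K\|I_Kh\|_{L^{p_2}}\lesssim K^{\frac1{p_1}-\frac1{p_2}}\|h\|_{L^{p_1}} .
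\end{equation}
For $h\in L^q$ with $q<\infty$, approximation by smooth functions gives
\begin{equation}\label{small}
\|R_Kh\|_{L^q}+K^{1/q'}\|I_Kh\|_{L^\infty}\longrightarrow0\qquad\text{as }K\to\infty,
\end{equation}
and the left-hand side is at most $C\|h\|_{L^q}$.

\section{Proof of Theorem \ref{main}}

We insert the travelling wave into the given data near $x_1=0$ and join it to a smooth solution by finite speed of propagation.

\subsection*{The initial data}
Choose $\alpha>3/7$ with $\alpha(k-1)(q-1)<1$, and then $\mu$ with
\[
\alpha(k-1)<\mu-1<\frac1{q-1}.
\]
Since $k,q\ge2$, we have $\alpha<1$ and $1+\alpha<\mu<2$. Choose $E_*\ne0$ with $|E_*-\bar E_1(0)|<\varepsilon/2$. Let $(f^*,E^*,B^*)$ be the wave of Proposition~\ref{wave}. By part (b) and the choice of $\mu$, the function $\int\langle v\rangle^kf^*dv$ is integrable in $\xi$, and $E^*,B^*\in L^q$.

Let $0<\delta<\min(\xi_0,1)/8$. Let $0\le\omega(x_1)\le1$ be a smooth cutoff that equals $1$ for $|x_1|\le\delta$ and vanishes for $|x_1|\ge2\delta$. Define
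\begin{gather*}
f_0=\omega f^*+c_\delta(1-\omega)\bar f,\qquad
(E_{0,\perp},B_0)=\omega\,(E^*_\perp,B^*)+(1-\omega)(\bar E_\perp,\bar B),\\
E_{0,1}(x_1)=E_*+\int_0^{x_1}\Big(n_0-\int f_0\,dv\Big)dx_1' .
\end{gather*}
The constant $c_\delta$ is fixed by $\iint f_0\,dx\,dv=n_0$, which makes $E_{0,1}$ periodic. Since $\iint\bar f\,dx\,dv=n_0$, we have $c_\delta\to1$ as $\delta\to0$.

These data satisfy \eqref{G}, coincide with the wave for $|x_1|\le\delta$, and are smooth for $x_1\ne0$. As $\delta\to0$, dominated convergence gives $f_0\to\bar f$ in $L^1_k$ and $(E_{0,\perp},B_0)\to(\bar E_\perp,\bar B)$ in $L^q$. Moreover, $E_{0,1}\to\bar E_1+E_*-\bar E_1(0)$ uniformly. We fix $\delta$ so small that $c_\delta>0$ and (iv) holds.

\subsection*{Gluing}
Multiply the data by a smooth non-negative cutoff that vanishes near $x_1=0$ and equals $1$ for $|x_1|\ge\delta/4$. The resulting data are smooth and compactly supported in $v$. Let $(\tilde f,\tilde E,\tilde B)$ be the solution on $[-T_0,T_0]$ given by Lemma~\ref{smooth}(a).

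Choose $R\ge1$ that bounds the velocity support of $\tilde f$, and also that of $f^*$ for $\delta/4\le|\xi|\le\delta$. Put $T=\min(T_0,\delta/(16R))$. In the two regions
\[
\frac\delta4+R|t|\le|x_1|\le\delta-R|t|,\qquad|t|\le T,
\]
we have $\delta/4\le|\xi|\le\delta$. Both solutions are smooth there and have the same data, so they agree by Lemma~\ref{smooth}(b). These regions contain a neighbourhood of $|x_1|=\delta/2$ for each $|t|\le T$. We may therefore define
\[
(f,E,B)=\begin{cases}(f^*,E^*,B^*),&|x_1|<\delta/2,\\ (\tilde f,\tilde E,\tilde B),&|x_1|\ge\delta/2 .\end{cases}
\]
This triple solves \eqref{V}--\eqref{M} and has the initial value $(f_0,E_0,B_0)$. In the outer region $\partial_t(\partial_1E_1+n)=0$ and $\partial_tB_1=0$, so \eqref{G} holds there as well.

Property (i) follows from the continuity of translations, and (ii) from Proposition~\ref{wave}(a). Since $f\in W^{1,1}_{loc}$, the chain rule shows that $\eta(f)$ solves \eqref{V}.

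\subsection*{The energy balance}
Outside the plane $x_1=t$ the solution is smooth with locally bounded velocity support, so \eqref{local} holds there. Near the plane, $\mathcal U$ and $\mathcal Q_1$ are integrable functions of $\xi$, and
\[
\partial_t\mathcal U+\partial_1\mathcal Q_1=\frac d{d\xi}(\mathcal Q_1-\mathcal U)
\]
in the sense of distributions. By \eqref{fields} we have $(E\times B)_1=|a'|^2$ and $|E|^2+|B|^2=2|a'|^2+(\psi')^2$. Hence
\[
\mathcal Q_1-\mathcal U=\frac12\int w|v|^2f\,dv-\frac{(\psi')^2}2 .
\]
This function is constant on either side of $\xi=0$, by \eqref{local}. By Proposition~\ref{wave}(a) and (c), it drops by $\Pi$ at $\xi=0$. We conclude that
\[
\partial_t\mathcal U+\nabla\cdot\mathcal Q=-\Pi\,\delta_{\{x_1=t\}}\qquad\text{on }(-T,T)\times\T^3 .
\]
Integrating over the torus, and using the continuity of $\En$ provided by (i), we obtain $\En(t)=\En(0)-\Pi t$.

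The same argument applies to the density $\int\eta(f)\,dv$ and its flux $\int v_1\eta(f)\,dv$. Their difference has no jump, by Proposition~\ref{wave}(c). This gives the remaining part of (iii) and completes the proof of Theorem~\ref{main}. \qed

\section{Energy conservation for planar solutions}\label{cons}

As in the Onsager theory for the Euler equations \cite{CET}, we estimate the flux of energy through a cutoff. Here the cutoff acts both on frequencies and on velocities. Particles with $v_1$ near $\pm1$ fill little volume in velocity space. For the others we integrate by parts along the flow, which is the non-resonance idea of \cite{GS,BGP}.

\begin{proof}[\textbf{Proof of Theorem \ref{rigid}}]
By lowering $k$ and $q$ we may assume that $(k-1)(q-1)=7/3$, still with $k,q\ge2$. We write $x$ for $x_1$. For $V\ge1$ put
\[
K=V^{q(k-1)},\qquad\delta=V^{-2/3}.
\]
Then
\begin{equation}\label{scales}
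K^{1/q}=V^{k-1},\qquad K^{1/q'}=V^{7/3}=V\delta^{-2}=V^3\delta,\qquad K\ge V^{10/3}.
\end{equation}
All limits below are taken as $V\to\infty$.

\step1 \emph{The flux.}
Let $\zeta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\zeta_V=\zeta(|v|/V)$, and let $h_V$ be the radial function with $h_V(0)=0$ and $\nabla h_V=\zeta_Vv$. It differs from a test function by a constant. The total mass equals $n_0$ at all times by \eqref{G}, so we may test \eqref{V} with $h_V$. The magnetic term drops out.

We add the energy identity for the mollified Maxwell equations. The quantity
\[
\En_V=\iint h_Vf\,dx\,dv+\frac12\int\big(E\cdot S_KE+B\cdot S_KB\big)\,dx
\]
then satisfies
\begin{equation}\label{flux}
\En_V(t)-\En_V(0)=\int_0^t\!\!\iint\big((1-\zeta_V)\,v\cdot S_KE-\zeta_V\,v\cdot R_KE\big)f\,dx\,dv\,dt' .
\end{equation}
We have $\En_V(t)\to\En(t)$ for every $t$. It remains to show that the right-hand side tends to zero.

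By \eqref{young} and \eqref{scales}, the first term is bounded by
\[
CK^{1/q}V^{1-k}\int_0^T\!\!\iint_{|v|\ge V}|v|^kf\,dx\,dv\,dt=C\int_0^T\!\!\iint_{|v|\ge V}|v|^kf\,dx\,dv\,dt\longrightarrow0 .
\]
The longitudinal part of the second term tends to zero because, by \eqref{G}, \eqref{interp} and \eqref{young},
\[
\|R_KE_1\|_{L^\infty}=\|I_K(n_0-n)\|_{L^\infty}\lesssim K^{-2/5}.
\]
For the transverse part we write $E_\perp=u_++u_-$, where
\[
u_\pm=\tfrac12(E_\perp\mp e_1\times B),\qquad(\partial_t\pm\partial_x)u_\pm=-\tfrac12j_\perp .
\]
We treat $u=u_+$, with $w=v_1-1$. The argument for $u_-$ is identical, with $w=v_1+1$. We must show that
\begin{equation}\label{goal}
\int_0^t\!\!\iint\zeta_V\,v_\perp\cdot R_Ku\;f\,dx\,dv\,dt'\longrightarrow0 .
\end{equation}

\step2 \emph{A weighted moment bound.}
Let
\[
M(t,x)=\int_{|v|\le2V}\langle v\rangle\min\Big(1,\frac{\delta^2}{w^2}\Big)f\,dv .
\]
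We claim that
\begin{equation}\label{Mbound}
\sup_t\|M(t)\|_{L^{q'}}\lesssim1\qquad\text{uniformly in }V .
\end{equation}
Put $N=\int\langle v\rangle^kf\,dv$. Since $f$ is bounded and $\int_\R\min(1,\delta^2/w^2)\,dw=4\delta$, we have
\[
M\lesssim\delta V^3=V^{7/3},\qquad M\lesssim\delta R^3+R^{1-k}N\quad\text{for all }R\ge1 .
\]
The choice $R=\max\big(1,(N/\delta)^{1/(k+2)}\big)$ gives $M^{(k+2)/3}\lesssim\delta^{(k-1)/3}(1+N)$. Also,
\[
q'=1+\frac37(k-1)=\frac{k+2}3+\frac2{21}(k-1).
\]
Combining the two bounds for $M$, we obtain
\[
M^{q'}\lesssim V^{\frac29(k-1)}\,\delta^{\frac13(k-1)}(1+N)=1+N .
\]
This proves \eqref{Mbound}.

\step3 \emph{Resonant and non-resonant particles.}
We split \eqref{goal} by means of $\zeta^\delta=\zeta(|w|/\delta)$. The part containing $\zeta^\delta$ is at most
\[
C\int_0^T\|R_Ku\|_{L^q}\|M\|_{L^{q'}}\,dt .
\]
It tends to zero by \eqref{small}, \eqref{Mbound} and dominated convergence.

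For the remaining part put
\[
A=I_Ku,\qquad b(v)=\zeta_V(1-\zeta^\delta)\frac{v_\perp}w .
\]
Then
\[
(\partial_t+v_1\partial_x)A=w\,R_Ku-\tfrac12I_Kj_\perp .
\]
By \eqref{interp} and \eqref{young}, $A$ is bounded and $\partial_tA,\partial_xA\in L^\infty_tL^2_x$. The function $b$ is smooth and compactly supported, and $f$ is bounded. By approximation, $b\cdot A$ is therefore an admissible test function for \eqref{V}, and
\begin{multline*}
\int_0^t\!\!\iint\zeta_V(1-\zeta^\delta)\,v_\perp\cdot R_Ku\;f
=\Big[\iint b\cdot A\,f\Big]_0^t+\frac12\int_0^t\!\!\iint b\cdot I_Kj_\perp\,f\\
+\int_0^t\!\!\iint A\cdot\big((E+v\times B)\cdot\nabla_v\big)b\;f .
\end{multline*}

We have $|b|\le|v|/\delta$. By \eqref{interp}, \eqref{young} and \eqref{scales}, the first two terms on the right are bounded by a constant times
\[
\delta^{-1}\sup_t\big(\|A\|_{L^\infty}\|m_1\|_{L^1}+\|I_Kj\|_{L^5}\|m_1\|_{L^{5/4}}\big)\lesssim V^{2/3}\big(V^{-7/3}+K^{-2/5}\big)\lesssim V^{-2/3}.
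\]
On the support of $b$ we have $|w|\ge\delta$, $|v|\le2V$ and $|\nabla_vb|\lesssim\langle v\rangle/w^2$. Hence
\[
|E+v\times B|\,|\nabla_vb|\lesssim\big(|E|+|B|\big)\,V\delta^{-2}\,\langle v\rangle\min\Big(1,\frac{\delta^2}{w^2}\Big)\mathbf 1_{\{|v|\le2V\}} .
\]
Since $V\delta^{-2}=K^{1/q'}$, the last term is at most
\[
C\int_0^TK^{1/q'}\|I_Ku\|_{L^\infty}\,\|(E,B)\|_{L^q}\,\|M\|_{L^{q'}}\,dt .
\]
This tends to zero by \eqref{small}, \eqref{Mbound} and dominated convergence. Thus \eqref{goal} holds, and \eqref{flux} gives $\En(t)=\En(0)$.
\end{proof}

\begin{rem}
With a three-dimensional mollifier, the identity \eqref{flux} holds for all weak solutions. Suppose that $E\in L^\infty_tL^q_x$ and $m_1\in L^\infty_tL^{q'}_x$ for some $2\le q<\infty$. Then its right-hand side tends to zero by H\"older's inequality and dominated convergence, so energy is conserved. This elementary criterion covers the range $(k-1)(q-1)\ge4$, because $m_1\lesssim m_k^{4/(k+3)}$. With $q=2$ it also covers solutions with bounded $n$, because $m_1^2\le n\,m_2$.
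\end{rem}

\end{document}
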